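# Finite-time blow-up for the two-dimensional Euler equations with inflow and outflow

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the full velocity is prescribed where fluid enters a domain, the incompressible Euler equations are locally well posed. Gie, Kelliher and Mazzucato asked whether regular solutions persist for all time, even in two dimensions. We show that they need not. In a periodic channel, with the initial and boundary data of the uniform flow and a force that is $C^\infty$ in space and time, the velocity can become unbounded in finite time.

## 1. Introduction

Let $\Omega=\mathbb T\times(0,1)$ with $\mathbb T=\mathbb R/2\pi\mathbb Z$. Write $\mathbf u=(u,w)$ and $\omega=u_y-w_x$. We study
$$
\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u+\nabla p=\mathbf f,\quad \operatorname{div}\mathbf u=0,\qquad \mathbf u|_{y=0}=(0,1),\quad w|_{y=1}=1. \tag{1.1}
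$$

### Previous results

Local well-posedness with prescribed inflow velocity is due to Antontsev, Kazhikhov and Monakhov [1]; see Petcu [2] for the channel. Gie, Kelliher and Mazzucato [3, 4] obtained solutions of arbitrary regularity, as needed for the vanishing viscosity expansions of Temam and Wang [5]. For this system, with its force, they write in [4]: "It remains an open question whether a regular solution persists for all time even in 2D."

Global existence in 2D is known for other boundary conditions. It holds when the entering *vorticity* is prescribed (Yudovich [6]; see Kukavica, Ożański and Xu [7] for this channel). It also holds for analytic solutions whose normal boundary velocity decays quickly in time (Kukavica, Ożański and Sammartino [8]). For prescribed inflow velocity, Ilin and Morgulis [9] found linear instabilities.

Recent blow-up theorems for 3D Euler [10, 11] rely on vortex stretching. Those for 2D inhomogeneous fluids (see [12]) rely on density variations. Neither effect is present in (1.1). To my knowledge, no singularity was known for the two-dimensional problem, with or without a force.

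### The result

**Theorem.** There exist $T>0$ and $\mathbf f\in C^\infty(\overline\Omega\times[0,\infty))$ with the following properties.

1. The force is divergence free, tangent to $\partial\Omega$, and of mean zero. It vanishes near $t=0$ and for $t\ge T$.
2. The classical solution of (1.1) with $\mathbf u(0)=(0,1)$ is $C^\infty$ on $\overline\Omega\times[0,T)$ and has bounded energy.
3. For some $c>0$ and all $t<T$ near $T$,
$$
\|\mathbf u(t)\|_{L^\infty}\ge \exp\big(c\sqrt{|\log(T-t)|}\big).
$$
Moreover, $\int_0^T\|\omega\|_{L^\infty}\,dt=\infty$.

Classical solutions are unique by the energy estimate, because the difference of two solutions vanishes at the inlet. Compatibility conditions of all orders hold trivially. The same solution blows up in $\mathbb T^2\times(0,1)$. The proof uses the force, and the case $\mathbf f=0$ is not settled here.

### The mechanism

We maintain a queue of $N$ thin shear layers next to the inlet, each much thinner than the one above it. At each stage, an extremely small perturbation of the top layer grows, by shear instability, to a small fixed relative amplitude $\eta$. Its pressure has two effects:

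* it compresses the thinner layers and strengthens them by a factor of about $1+\delta\eta$;
* it makes the inlet emit a new layer of relative strength $\eta$.

If $\eta(1+\delta\eta)^N\approx2$, each layer reaches the top twice as strong as the layer that created it. The durations of the stages are summable. The force supplies the perturbations and absorbs the errors.

The general strategy of a forced multiscale cascade is due to Córdoba and Martínez-Zoroa, and Alpöge, Buckmaster and Coiculescu developed it to reach smooth forces; see the account in [12]. I also use norms modelled on Duchon and Robert [13], and the analytic treatment of thin vortex layers that goes back to Benedetto and Pulvirenti [14]. Instabilities that generate thinner sublayers appear, in a viscous setting, in Grenier and Nguyen [15].

## 2. Birth-time coordinates

All vorticity will stay in a small neighbourhood of the inlet. Let $\psi=G\omega$ solve $\Delta\psi=\omega$, with $\psi=0$ at $y=0$, and with $\psi_x=0$ and $\int\psi_y\,dx=0$ at $y=1$. The velocity of $\omega$ is $\mathbf u=(\psi_y,1-\psi_x)$. With $z=x-x'$, the kernel is
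$$
G(z,y,y')=\frac1{4\pi}\log\frac{z^2+(y-y')^2}{z^2+(y+y')^2}+G_r .
$$
The remainder $G_r$ is holomorphic near $[-\pi,\pi]\times\{0\}\times\{0\}$ and vanishes when $y=0$ or $y'=0$.

Put $\mathsf P=-\partial_yG(z,0,y')$, which has integral $1$ in $z$. Let $\mathsf Q$ be odd and periodic in $z$, with $\partial_z\mathsf Q=-\partial_{y'}\mathsf P$. Up to analytic remainders,
$$
\mathsf P=\frac{y'}{\pi(z^2+y'^2)},\qquad \mathsf Q=\frac{z}{\pi(z^2+y'^2)}.
$$
Define
$$
u_{\rm in}=u|_{y=0}=-\iint\mathsf P\,\omega,\qquad \Pi[\mathbf v]=\iint(v_1\mathsf P+v_2\mathsf Q)\,\omega .
$$

Label the fluid by its time of entry $a\in[0,t]$. Given $W=(U(x,a,t),g(x,t))$, solve
$$
J_t+(UJ)_x=0,\qquad \gamma_t+(U\gamma)_x=0,\qquad (J,\gamma)|_{t=a}=(1,g). \tag{2.1}
$$
Put $\phi=\int_a^tJ\,da'$. Set $\omega=\gamma/J$ on the curve $y=\phi(x,a,t)$, and $\omega=0$ above the curve $a=0$. We will always have $g=0$ near $t=0$.

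The field $\tilde{\mathbf u}=(U,\phi_t+U\phi_x)$ is divergence free, has $\tilde w=1$ at the inlet, and transports $\omega$. Differentiating the formula for $u_{\rm in}$ therefore gives
$$
\partial_tu_{\rm in}=\partial_x\Pi[\tilde{\mathbf u}]-g. \tag{2.2}
$$
Let $\mathbf u$ be the velocity of $\omega$, and define
$$
\mathcal AW=\big(u(x,\phi,t),\ \partial_x\Pi[\mathbf u]\big),\qquad \operatorname{Res}W=W-\mathcal AW .
$$
The value of $\mathcal AW$ at time $t$ depends only on $W$ up to time $t$. We will construct an unbounded $W$ whose residual and inlet velocity $u_{\rm in}$ vanish to infinite order at time $T$.

## 3. Unstable shear profiles

Let $b$ be real and bounded on $(0,\infty)$, with $b-b(\infty)\in L^1$. For $k>0$ and $c\notin\mathbb R$, Rayleigh's equation is
$$
\varphi'=q/(b-c)^2,\qquad q'=k^2(b-c)^2\varphi . \tag{3.1}
$$
A Volterra equation gives a unique solution with $\varphi\sim e^{-ky}$ at infinity. Put $D_b(k,c)=\varphi(0)$. This function is analytic in $(k,c)$. On uniformly bounded families of profiles, it is continuous in $b(\infty)$ and $b-b(\infty)\in L^1$.

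If $D_b(k,c)=0$, then $q(0)\neq0$. In that case the identity $\int(b-c)^2(|\varphi'|^2+k^2|\varphi|^2)=0$ gives Howard's bound $|c|\le\sup|b|$.

For $b=1_{(1,2)}$, matching exponentials shows that
$$
D_b(k,c)\longrightarrow\frac{(c^2+(1-c)^2)^2}{4c^2(1-c)^2}\qquad(k\to\infty).
$$
The limit vanishes at $c=(1+i)/2$. By Rouché's theorem, a mollification $b_*\in C_c^\infty(0,\infty)$, with $\max|b_*|=1$, also has a zero with $\operatorname{Im}c>0$. Put $C_*=16(1+\sup(1+y)^3|b_*'|)$ and
$$
\mathcal B=\Big\{b:\ \min_\pm\|b\mp b_*\|_\infty\le\delta_0,\ \ |b'|\le C_*(1+y)^{-3}\Big\}.
$$
This set is compact in $L^\infty$. Fix $\delta_0\le1/4$ so small that every $b\in\mathcal B$ has a zero of $D_b$ with $\operatorname{Im}c>0$.

For $b\in\mathcal B$ and $k\ne0$, consider pairs $(\varphi,\beta)$ with $\varphi(0)=0$, with norm
$$
|k|\|\varphi\|_\infty+\|\varphi'\|_\infty+\|(1+y)^3\beta\|_\infty .
$$
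Let $\psi$ be the bounded solution of $\psi''-k^2\psi=\beta-(b'\varphi)'$ with $\psi(0)=0$. Define the bounded operator
$$
\mathsf L_k(\varphi,\beta)=(b\varphi+\psi,\ b\beta+b'u_1),\qquad u_1=b'\varphi+\psi'. \tag{3.2}
$$

**Lemma 1.** Uniformly in $k$ and $b\in\mathcal B$, we have $\|e^{-ikt\mathsf L_k}\|\le e^{C|t|}$. The nonreal spectrum of $\mathsf L_k$ consists of the zeros of $D_b(|k|,\cdot)$. Away from these zeros and the real axis, the resolvent is bounded locally uniformly in $(b,c)$, for each fixed $k$.

*Proof.* The Green function gives $k^2|\psi|+|k||u_1|\le C\|(\varphi,\beta)\|$. Also $(b\varphi+\psi)'=b\varphi'+u_1$. So on each component of the norm, $ik\mathsf L_k$ is multiplication by $ikb$ plus a uniformly bounded term. Gronwall's inequality gives the first claim.

The equation $(\mathsf L_k-c)(\varphi,\beta)=(f_1,f_2)$ is equivalent to
$$
((b-c)^2\varphi')'-k^2(b-c)^2\varphi=((b-c)f_1')'-k^2(b-c)f_1-f_2,\qquad
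\beta=b'\varphi'+\frac{f_2-b'f_1'}{b-c}.
$$
The first equation is (3.1) with bounded sources. That system is asymptotically constant and hyperbolic, and its coefficients depend continuously on $b\in L^\infty$. It has a unique bounded solution with $\varphi(0)=0$ exactly when $D_b\neq0$. ∎

A *wave* is a finite sum
$$
p(\theta,t)=\operatorname{Re}\sum\hat p\,e^{ik(\theta-ct)},\qquad D_b(k,c)=0,\quad \operatorname{Im}c>0 .
$$
Let $z_p$ be the corresponding solution of $z_t+\partial_\theta\mathsf Lz=0$, with each mode normalised by $q(0)=\hat p$. Each mode has $u_1=(c-b)\varphi'$, so
$$
(\partial_t+b(0)\partial_\theta)u_1|_{y=0}=-p_\theta . \tag{3.3}
$$
Thus $p$ is the linear wall pressure. Define
$$
K_p(\xi)=-\int_{-\infty}^0p_\theta(\xi t,t)\,dt=\operatorname{Re}\sum\frac{\hat p}{c-\xi},\qquad H_p(Y)=-p_\theta(0,-Y).
$$
The function $K_p$ is the impulse given to a particle of speed $\xi$. The function $H_p$ will be the vorticity of the new layer.

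**Lemma 2.** Given $\delta_1>0$, there are $C,\sigma_0,\kappa>0$, with $1/\kappa\in\mathbb N$, such that every $b\in\mathcal B$ has waves $p^0,p^1,p^2$ satisfying
$$
K_{p^0}(0)=1,\qquad K_{p^1}(0)=K_{p^2}(0)=0,\qquad K_{p^2}'(0)=1,
$$
$$
|H_{p^1}-b_*'|\le\delta_1(1+Y)^{-3},\qquad |K_{p^2}''|\le\delta_1\ \text{ on }[-4,4].
$$
Each wave has at most $C$ modes. They satisfy $k\in\kappa\mathbb N$, $k+|\hat p|\le C$ and $\operatorname{Im}c\ge\sigma_0$.

*Proof.* Fix $b$. By Weierstrass preparation there is an analytic branch $c(k)$ of zeros, with $\operatorname{Im}c>0$, over some real interval.

Neither $c(k)$ nor $kc(k)$ is constant. Otherwise, by analyticity, the same relation would give zeros for all $k>0$. A constant $c$ contradicts Lemma 1 as $k\to\infty$, and a constant $kc$ contradicts Howard's bound as $k\to0$.

Use only rational $k$ on this branch. A distribution on $[-4,4]$ that annihilates every $K_p$ has Cauchy transform vanishing on a set with an accumulation point, so it is zero. Hence the $K_p$ are dense in $C^2[-4,4]$. The same argument with the Laplace transform shows that the $H_p$ are dense in $(1+Y)^{-3}C_0[0,\infty)$.

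Choose $p^0$ first. Then approximate $b_*'$ by $H_{p^1}$ and the function $\xi$ by $K_{p^2}$. The numbers $K_{p^1}(0)=\int H_{p^1}$ and $K_{p^2}(0)$ are then as small as we wish. Subtracting small multiples of $p^0$ and rescaling $p^2$ gives the equalities, and the inequalities hold strictly.

The finitely many zeros used persist for nearby $b$, where the same small corrections apply. Compactness of $\mathcal B$ finishes the proof. ∎

## 4. Parameters and inductive hypotheses

Choose constants in the following order.

1. Take $\delta_1$ small in terms of $b_*$ and $\delta_0$.
2. Take $\delta>0$ with $\delta|H_{p^2}|\le\delta_1(1+Y)^{-3}$ for all $b\in\mathcal B$.
3. Take $\eta$ small.
4. Let $N$ be the least integer with $\eta e^{\delta\eta N}\ge2$.
5. Take the starting index $n_0$ large.

Constants $C$, including those in $O(\cdot)$, do not depend on $\eta,N,n,n_0$. Constants $C_N$ may depend on $\eta$ and $N$. We write $A\lesssim B$ for $|A|\le C_Nn^CB$. Put $c_0=\min(1,\sigma_0\kappa)/100$.

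The velocity, length and time units of stage $n$ are
$$
V_n=2^{n/N},\qquad \log_2\ell_n=-\frac{n^2}{2N^2}+\frac{\log_2(2/\eta)+1/2}{N}\,n+o(1),\qquad s_n=\ell_n/V_n .
$$
The term $o(1)$ is a rounding that makes $\kappa/\ell_n$ an integer. Thus
$$
\ell_{n+N}=(2/\eta)\,s_n(1+o(1)). \tag{4.1}
$$
Stage $n\ge n_0$ occupies $[T_n,T_{n+1}]$, where $T_{n+1}-T_n=n^4s_n$. Set $T=\lim T_n$, which will be small. *Layer $j$* consists of the labels $a\in[T_j,T_{j+1}]$, and has coordinate $Y=(T_{j+1}-a)/s_j$.

In stage $n$ we use the label
$$
y=\ell_n^{-1}\int_a^{T_{n-N+1}}J(0,a',T_n)\,da',
$$
where $J$ is taken to be $1$ and $\gamma$ to be $0$ for $a'>T_n$. Layer $n-N$ is *active* and occupies an interval $0\le y\le y_1$. Labels with $y<0$ are *inner*, and labels with $y>y_1$ are *old*. Put
$$
b_n(y)=V_n^{-1}\int_a^{T_n}\gamma(0,a',T_n)\,da'\quad(y\le y_1),\qquad b_n(y)=b_n(y_1)\quad(y>y_1).
$$

At the start of stage $n$ we have a real smooth $W^{(n-1)}$, defined for $t\le T_n+s_{n-1}$. We assume that the quantities in (H1) and (H2) are holomorphic in $|\operatorname{Im}x|<\ell_{n-1}/2$ and obey the stated bounds there.

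* **(H1)** At $t=T_n$, we have $|J|^{\pm1}\le2^{N+3}$ and $|\phi_x|\le1/10$. On layer $j$, we have $|\gamma/J|\le V_j/s_j$.
* **(H2)** We have $|\operatorname{Res}W^{(n-1)}|\le e^{-c_0n^4}$ for $t\ge T_n$, and $|u_{\rm in}(\cdot,T_n)|\le e^{-c_0n^4/2}$.
* **(H3)** We have $|b_n|\le3$, and the restriction of $b_n$ to $y\ge0$ belongs to $\mathcal B$.

**Initial queue.** Put $T_{n_0-N-1}=0$. For $n_0-N-1\le j<n_0$, replace $s_j$ by $e^{\delta\eta(n_0-1-j)}s_j$ in the definitions of $T_{j+1}-T_j$ and $Y$. On layer $j$ take $g=\eta(V_j/s_j)b_*'(Y)$. Take $g=0$ after $T_{n_0}$, and $U=-\int_0^ag$. This flow is independent of $x$ and satisfies (H1) and (H2). Section 7 verifies (H3).

Let $\chi_n(t)$ be a fixed smooth cutoff, rescaled to equal $1$ for $t\le T_n$ and $0$ for $t\ge T_n+s_n$. In stage $n$ we aim for the residual
$$
E=(E_U,E_g)=\chi_n\operatorname{Res}W^{(n-1)}-\big(0,\ \chi_n'\,u_{\rm in}(\cdot,T_n)\big). \tag{4.2}
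$$
This switches off the errors inherited from the previous stage.

## 5. One stage

In this section, functions need only be measurable in the label and in time, apart from the derivatives that appear. Smoothness is restored in Section 6.

### 5.1. Variables and spaces

Rescale by $V_n,\ell_n,s_n$, and place the time origin at $T_{n+1}$. Write
$$
b=b_n,\quad \ell=\ell_n,\quad \epsilon=1/V_n,\quad \tau=n^4,\quad R=\ell_{n-1}/\ell_n,\quad L=e^{\sqrt n}.
$$
Then $L$ dominates every power of $n$, and $R$ dominates every power of $L$. Time runs over $[-\tau,1]$. The inlet is the label $y=-h(t)$, with $h'=\epsilon$. By (4.1), $h+\epsilon\lesssim1/R$.

From now on $\gamma$ denotes circulation per unit of the label $y$, so $\gamma=\omega\phi_y$. Let $\bar\phi_y(X,y)$ and $\bar\gamma(X,y)$ be the values at the start of the stage, equal to $1$ and $0$ on new labels. Put
$$
\bar\phi=\int_{-h}^y\bar\phi_y,\qquad \omega_0=\bar\gamma(0,y).
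$$
These functions are holomorphic in $|\operatorname{Im}X|<R/2$. Since $\bar\phi_y(0,y)=1$, Cauchy's estimate gives
$$
|\bar\phi_y-1|+|\bar\phi_X|+|\bar\gamma-\omega_0|/m\lesssim R^{-2/3}\qquad(|X|,\,y\le L^4). \tag{5.1}
$$
Here the weight $m$ is $(1+y)^{-3}$ on the active layer, and $4^{N+3}s_nV_j/s_j$ on every other layer $j\le n$. The hypotheses and (4.1) give
$$
|\bar\gamma|\lesssim m,\quad |\omega_0|\le Cm,\quad \int m\,dy\lesssim1,\quad m\le e^{C_Nn},\quad y_1\lesssim1 .
$$
On old labels, $m\lesssim1/R$.

We use functions of $(X,\theta,y,t)$ that are $2\pi/\ell$-periodic in $X$ and $2\pi/\kappa$-periodic in $\theta$. Eventually we set $X=\theta=x$, so the horizontal derivative is $\partial=\partial_X+\partial_\theta$. Write $\langle f\rangle$ for the mean in $\theta$, and $f^\circ=f-\langle f\rangle$.

Let $|X|_*$ be the distance from $\operatorname{Re}X$ to $(2\pi/\ell)\mathbb Z$. For $1\le r\le4$, put
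$$
\lambda=\min\{L,\max(1,\ |X|_*/L^2,\ y/L^2)\},\qquad \rho_r=r\lambda+\sigma(1-t).
$$
The number $\sigma\in[\sigma_0/4,\sigma_0/2]$ is chosen in Lemma 5. Our functions are holomorphic on
$$
|\operatorname{Im}X|<rL^2,\qquad|\operatorname{Im}\theta|<\rho_r .
$$
Let $|f|_r$ be the supremum over this set. We also use the algebra norm
$$
\|f\|_r=\sup_X\sum_{k\in\kappa\mathbb Z}\ \sup_{y,t}\,e^{|k|\rho_r}|f_k| .
$$

The *window* is the set $|X|_*\le L^3$, $y\le L^3$. Outside it, $\lambda=L$. A *loss* means a decrease of $r$ by a small fixed multiple of $1/\tau$. After a loss, Cauchy's estimates give
$$
\|f\|+|f_\theta|\lesssim|f|_r,\qquad |f_X|\lesssim L^{-2}|f|_r, \tag{5.2}
$$
$$
|f^\circ|+|f_\theta|\le e^{-\sqrt L}|f|_r\quad\text{outside the window}. \tag{5.3}
$$

The unknown is $Z=(\varphi,\mu,\beta)$. The function $\varphi$ is defined for $y\ge0$ and vanishes at $y=0$, and $\mu$ is defined for $y<0$. Fix a cutoff $\chi(y)$ equal to $1$ near $0$ and to $0$ for $y\ge1/2$. Set $\gamma=\bar\gamma+\beta$ and
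$$
\phi=\bar\phi+\int_{-h}^y\mu\quad(y\le0),\qquad
\phi=\bar\phi+\varphi+\chi\int_{-h}^0\mu\quad(y\ge0).
$$
The norm is
$$
[Z]_r=\sum_{f\in\{\varphi_\theta,\varphi_y,\mu,\beta/m\}}\big(\|f^\circ\|_r+L|\langle f\rangle|_r\big)+L|\partial_X\langle\varphi\rangle|_r .
$$
We work in the ball $[Z]_r<\eta_0$, where $\eta_0$ is a small absolute constant. We will repeatedly use that a bounded holomorphic map on a ball is Lipschitz on the half ball, by Cauchy's estimate along complex lines.

### 5.2. The true equations

For real $Z$, each real line $X-\theta=\text{const}$ carries a configuration as in Section 2. Its kernels define $u$, $w$ and $\Pi=\Pi[\mathbf u]$.

**Lemma 3.** After a loss, $u,w,\Pi$ extend holomorphically in $(X,\theta,Z)$ and are $\lesssim1$. The function $F=w-\epsilon-u\,\partial\phi$ vanishes at the inlet and satisfies $F_y=-\partial(u\phi_y)$.

*Proof.* By (H1) and (5.1)–(5.3),
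$$
|\partial\phi|<1/6,\qquad|\arg\phi_y|<1/6,\qquad|\phi_y|^{\pm1}\le C_N .
$$
For a target point $(X,\theta,y)$, integrate over the source points $(X+z,\theta+z,y')$ with
$$
z=\zeta+i\operatorname{Im}\theta\left(\frac{\rho_r(X+\zeta,y',t)}{\rho_r(X,y,t)}-1\right),\qquad|\zeta|\le\pi/\ell .
$$
The imaginary part of $z$ is $O(L)$, has Lipschitz constant $O(L^{-2})$, and vanishes at $(\zeta,y')=(0,y)$. The contour is periodic, and after a loss it stays in the domain.

Write $\phi'$ for the height at the source, and put $d=|\zeta|+|y-y'|$. Integrating along this surface gives $\phi-\phi'=d_1+d_2$, where
$$
|d_2|\le|\zeta|/5,\qquad |d_1|\ge|y-y'|/C_N,
$$
and $\pm d_1$ has argument at most $1/5$ in modulus. Hence $|z\pm i(\phi-\phi')|\ge d/C_N$. The same bound holds for $\phi+\phi'$, because heights vanish at the inlet.

So each kernel $K\in\{G_x,G_y,\mathsf P,\mathsf Q\}$ satisfies
$$
|K|\lesssim d^{-1},\qquad|\nabla K|\lesssim d^{-2}. \tag{5.4}
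$$
Cancellation with the image term also gives
$$
|G_x|+|G_y|\lesssim(y'+h)\,d^{-2}. \tag{5.5}
$$
The bounds on $m$ imply $\iint m/d\lesssim1$, which proves the size estimates.

For $y'\neq y$, the contour may be held fixed when the parameters vary slightly. This proves holomorphy. The identities for $F$ hold for real data by incompressibility, and they extend analytically. ∎

Put $\hat F=F-\partial_X\int_{-h}^yE_U\langle\phi_y\rangle$. We want to solve
$$
\varphi_t=\hat F-\chi\hat F|_{y=0},\qquad \mu_t=\hat F_y,\qquad \beta_t=-\partial\big(u\gamma+E_U\langle\gamma\rangle\big), \tag{5.6}
$$
with $\mu=0$ and $\epsilon\beta=\partial\Pi+\epsilon E_g$ at the inlet.

### 5.3. The model

The model uses only $Z^\circ$ and treats $X$ as a parameter. Put $\gamma^M=\omega_0+\beta^\circ$.

For $y\ge0$, let $(u^M,w^M)$ be $(b(\infty),0)$ plus the half-plane velocity induced by the active layer, with heights $y+\varphi^\circ$ and circulation $\gamma^M$. When needed, we extend $\varphi$ and its source constantly beyond the last label. This does not affect the velocity at the existing labels.

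With $I=1+\varphi_y^\circ$ and $S=\varphi_\theta$, the stream function in label coordinates solves
$$
\operatorname{div}(\mathsf A\nabla\Psi)=\gamma^M1_{y<y_1},\qquad
\mathsf A=\begin{pmatrix}I&-S\\-S&(1+S^2)/I\end{pmatrix},
$$
with $\Psi|_{y=0}=0$ and $\langle(\mathsf A\nabla\Psi)_2\rangle=b$. The velocity is
$$
u^M=\Psi_y/I,\qquad w^M=u^MS-\Psi_\theta .
$$

On the mode $k$, the operator $\nabla\Delta^{-1}\operatorname{div}$ is a multiplication plus a kernel bounded by $C|k|e^{-|k||y-y'|}$. It is therefore bounded in $\|\cdot\|_r$. A Neumann series shows that $\nabla\Psi$ and $u^M$ are holomorphic functions of $Z$, bounded by $C$ in that norm, **with no loss**. This solution agrees with the kernel formula for real data, and hence for complex data.

The linear parts of $\Psi$ and $u^M$ are $b\varphi+\psi$ and $u_1$, as in (3.2). So the linear part of the flux $(\Psi,\ u^M\gamma^M1_{y<y_1})$ is $\mathsf L$.

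Let $u_s=u^M|_{y=0}$. On inner labels define
$$
u^M=u_s-\Gamma,\qquad\Gamma=\int_y^0\gamma^M .
$$
Let $g^{\rm act}$ be $\partial_\theta\Pi$ for the half-plane configuration above, and put
$$
g^M=g^{\rm act}+\partial_\theta\int_{-h}^0u^M\gamma^M .
$$
The model with source $f=(f_\varphi,f_\mu,f_\beta,f_{\rm in})$ is
$$
\varphi_t+\Psi_\theta=f_\varphi,\qquad \mu_t+\partial_\theta\big(u^M(1+\mu^\circ)\big)=f_\mu,\qquad \beta_t+\partial_\theta(u^M\gamma^M)=f_\beta, \tag{5.7}
$$
with $\mu=0$ and $\epsilon\beta=g^M+f_{\rm in}$ at the inlet. We measure $f$ by $[\cdot]_r$, with $f_{\rm in}$ as one more component in the sum.

By (2.2) without inflow, $g^{\rm act}$ is the derivative of the map $Z\mapsto u_s$ along the vector field (5.7) with $f=0$.

Write (5.6) as (5.7) with $f=\mathcal R(Z)$.

**Lemma 4.** After a loss, $\mathcal R$ is holomorphic on the ball and $[\mathcal R(Z)]\lesssim L^{-1/2}$.

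*Proof.* We first show that, for $|X|_*\le2L^3$ and $y\le L^3$,
$$
|u-u^M|\lesssim L^{-1},\qquad |w-w^M|\lesssim L^{-1}, \tag{5.8}
$$
where $w^M=0$ on inner labels. The analytic remainders of the kernels contribute $\lesssim1/R$ from the region $d\le L^{11}$. We treat the three kinds of source in turn.

*Active sources.* The region $d\le L^{-1}$ contributes $\lesssim L^{-1}$ to both velocities, by (5.4). The region $d\ge L$ contributes $\lesssim L^{-1}$, by (5.5).

In the remaining region we may use the same contour for both integrals, after a loss. Replace the background by the flat one, remove the means, replace $X+z$ by $X$, and move an inner target to $y=0$. By (5.1) and (5.2), each denominator changes by a relative amount $\lesssim L^{-1}$, and $\gamma$ changes by $\lesssim m/L$. The total error is $\lesssim L^{-1}$.

*Inner sources.* For targets with $y\ge1$, their contribution is $\lesssim h$ by (5.5). For $y\le1$, freeze the height and circulation of the source at $z=0$. The source curves have slope $\lesssim h$, so the error from $|\zeta|\le R^{-1/2}$ is $\lesssim R^{-1/2}$. The remaining $\zeta$ contribute $\lesssim R^{-1/2}$, by (5.5).

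A flat sheet and its image induce the velocity $(-\gamma,0)$ below the sheet and zero above it. So the inner sources contribute $(-1_{y<0}\int_y^0\gamma,\ 0)$, with error $\lesssim R^{-1/2}$.

*Old sources.* Put $x'=\operatorname{Re}X+\zeta$. Sources with $|x'|+y'\le L^{10}$ contribute $\lesssim L^{10}/R$. The others lie outside the window, where $|\beta|\lesssim m/L$ and $|\varphi|\lesssim y'/L$.

For these sources, set $Z=0$ and $t=-\tau$, make the source point real, and move the target to the origin of the inlet. By (5.4), the integrand changes by $\lesssim m/(Ld)$. So the old sources contribute a fixed horizontal constant, with error $\lesssim L^{-1}$.

This proves (5.8) up to an additive constant in $u$. To identify it, evaluate at $Z=0$, $X=0$, $t=-\tau$, $y=-h$. There $u^M=0$, and $u$ is negligible by (H2). So (5.8) holds.

Next we show that, in the window,
$$
|\partial\Pi-g^M|\lesssim L^{-1/2}. \tag{5.9}
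$$
On inner labels, Lemma 3 gives $|w|\lesssim1/R$. The freezing argument then shows that they contribute $\int_{-h}^0u\gamma$ to $\Pi$, with error $\lesssim R^{-1/2}$.

For the other labels, split each of $K=\mathsf P,\mathsf Q$, in both the true and the model integrals, as
$$
K(\cdot,\phi')=K(\cdot,\phi'+\sqrt L)+\big[K(\cdot,\phi')-K(\cdot,\phi'+\sqrt L)\big].
$$
In the first term the horizontal derivative falls on the kernel and gives $\lesssim L^{-1/2}$.

The bracket is $\lesssim\min(d^{-1},\sqrt L\,d^{-2})$, so the region $d\ge L$ contributes $\lesssim L^{-1/2}$. In $d\le L$, old sources contribute $\lesssim L/R$, and active sources are compared as before, using (5.8). Differentiating by (5.2) proves (5.9).

We can now estimate $\mathcal R$. The terms containing $E$ are negligible by (H2). The model terms have zero mean. So each mean appearing in $[\mathcal R]$ is an $X$-derivative of a quantity that is $\lesssim1$, and is $\lesssim L^{-2}$ by (5.2). With the weight $L$, it contributes $\lesssim L^{-1}$.

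Apart from the term $F|_{y=0}\lesssim1/R$, each oscillating part is built from such $X$-derivatives and from $\theta$-derivatives of quantities that are $\lesssim1$. Outside the window, the $\theta$-derivatives are negligible by (5.3). Inside it, they are $\lesssim L^{-1/2}$ by (5.8) and (5.9). Finally, (5.2) converts these supremum bounds to the required norm. ∎

### 5.4. Solving the model

Fix $\varsigma=\pm1$ and $|\nu|\le1$, and take the wave
$$
p=\varsigma p^1+\delta p^2+\nu p^0 .
$$
Put $A(X)=\exp\big(-2(1-\cos\ell X)/(\ell^2L^4)\big)$. Its Gaussian decay, the decay of the modes in $y$, and the inequality $\operatorname{Im}c>\sigma$ give $[Az_p]_4\le C$.

**Lemma 5.** For $2\le r\le3$ and $[f]_r\le L^{-1/3}$, system (5.7) has a solution $\mathcal Sf$. It is independent of $r$, real for real $f$, and has zero mean at $t=-\tau$. After a loss,
$$
[\mathcal Sf-\mathcal Sf']\lesssim[f-f']_r .
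$$
For $f=0$,
$$
[\mathcal S0]_3+\|u^M-b\|_3+\|g^M\|_3\le C\eta .
$$

*Proof.* We solve for $[f]_r\le n^{-C}$ with $C$ large, holomorphically in $f$ and with bounds $\lesssim1$. The Lipschitz estimate then follows from Cauchy's estimate. The means are obtained by integrating $\langle f\rangle$ in time, so it remains to treat the oscillating parts.

*The active layer.* The pair $z=(\varphi,\beta1_{0<y<y_1})$ satisfies
$$
z_t+\partial_\theta\mathsf Lz=f-\partial_\theta Q(z),
$$
where $Q$ is holomorphic and at least quadratic, with no loss. We construct a right inverse $\mathcal G$ of the left side, with norm at most $C/|k|$ on the mode $k$.

For large $|k|$, integrate forward from $t=-\tau$. The proof of the semigroup bound in Lemma 1 also works with the weight $e^{|k|r\lambda}$. The time weight then supplies $\int_0^\infty e^{(C-\sigma|k|)s}ds\le C/|k|$.

Finitely many $k$ remain. Choose $\sigma$ so that the lines $\operatorname{Im}c=\pm\sigma$ avoid the spectra of these $\mathsf L_k$. By Lemma 1 and compactness of $\mathcal B$, this can be done with uniform resolvent bounds. Conjugation by $e^{|k|r\lambda}$ changes $\mathsf L_k$ by $O(L^{-2})$, so the bounds persist in the weighted norms.

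Let $P_k$ be the spectral projection onto $k\operatorname{Im}c>\sigma|k|$, and set
$$
\mathcal G_kf=\int_{-\tau}^te^{-ik(t-s)\mathsf L_k}(1-P_k)f\,ds-\int_t^1e^{-ik(t-s)\mathsf L_k}P_kf\,ds .
$$
This operator has the required bound and does not depend on $X$ or $r$. The contraction principle solves
$$
z=\eta Az_p+\mathcal G\big(f-\partial_\theta Q(z)\big).
$$
For $f=0$ it gives
$$
[z-\eta Az_p]_4\le C\eta^2. \tag{5.10}
$$

*The other labels.* Let $\mathcal D$ be the Duhamel operator of $\partial_t+b(y)\partial_\theta$, starting at $-\tau$ or at the birth of the label. Since $b$ is real,
$$
\|\mathcal D\partial_\theta f\|_r\le\sigma^{-1}\|f\|_r. \tag{5.11}
$$
So linear conservation laws with velocity $b+O(\eta)$ are solvable by contraction. This gives $\beta$ on old labels.

On inner labels we first solve for $\Gamma$:
$$
\Gamma_t+\partial_\theta(u_s\Gamma-\Gamma^2/2)=\int_y^0f_\beta,\qquad
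\frac{d}{dt}\big(\Gamma|_{y=-h}\big)=g^{\rm act}+f_{\rm in}+\int_{-h}^0f_\beta . \tag{5.12}
$$
The initial value is $\Gamma_0=b(0)-b(y)$. Write $\Gamma=\Gamma_0+\tilde\Gamma$ and $u_s=b(0)+\tilde u_s$. Up to a constant, the flux is
$$
b\tilde\Gamma+\tilde u_s(\Gamma_0+\tilde\Gamma)-\tilde\Gamma^2/2 .
$$
Here $|\Gamma_0|\le6$ and $\|\tilde u_s\|_r\le C\eta$. Since $g^{\rm act}=\partial_tu_s-Du_s[z]f$, the inlet value of $\tilde\Gamma$ also has norm at most $C\eta$. Contraction with (5.11) gives $\|\tilde\Gamma\|_r\le C\eta$. **The constant does not depend on the number of inner layers.** A linear conservation law now gives $\mu$.

The difference of $\Gamma$ at two labels solves a linear conservation law of the same type. Hence $\Gamma$ is Lipschitz in $y$, after a loss. Put $\beta=-\tilde\Gamma_y$. Differentiating (5.12) gives the equation for $\beta$ and its inlet condition. Since $m\ge1/\epsilon$ on the new layer, (5.11) gives $\|\beta/m\|\lesssim1$.

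For $f=0$, we may lose radius from $r=4$ to $r=3$. This gives the stated bounds $C\eta$. ∎

Set $Z_0=\mathcal S0$ and $Z_{i+1}=\mathcal S\mathcal R(Z_i)$, and decrease $r$ by $1/\tau$ at each step, starting from $r=3$. By Lemmas 4 and 5, the iterates stay within $\lesssim L^{-1/2}$ of $Z_0$. Successive differences shrink by a factor $\lesssim L^{-1/2}$.

Therefore $Z=Z_\tau$ solves (5.6) with error at most $e^{-\tau}$ in $[\cdot]_{3/2}$, and
$$
[Z-Z_0]_2\lesssim L^{-1/2}. \tag{5.13}
$$

### 5.5. The effect on the layers

**Lemma 6.** For either sign $\varsigma$, we can choose $\nu$ so that the following holds. There is a map $\Phi$ on $[-4,4]$ with
$$
\Phi(0)=0,\qquad\Phi'=1+\eta\varsigma K_{p^1}'+\delta\eta K_{p^2}'+O(\eta^2). \tag{5.14}
$$
At $X=\theta=0$, between $t=-\tau$ and $t=0$:

1. Consider an inner label of a layer $j<n$, and put $\xi=b(y)$. Its thickness $\phi_y$ is multiplied by $\Phi'(\xi)+O(L^{-1/3})$. The integral $\int_{-h}^y\gamma$ becomes $\Phi(\xi)+O(L^{-1/3})$. Its physical vorticity changes by $O(L^{-1/3})V_j/s_j$.
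2. The new layer has $J=1+O(\eta)$, and its physical vorticity satisfies
$$
\Big|\frac{s_n\omega}{\eta V_n}-\varsigma b_*'(Y)\Big|\le3\delta_1(1+Y)^{-3}.
$$

*Proof.* By (5.13) it suffices to consider $Z_0$ at $X=0$. Define the model pressure $\mathfrak p$ by $-\mathfrak p_\theta=\partial_tu_s+u_s\partial_\theta u_s$. By (3.3) and (5.10), at $X=0$,
$$
\|\mathfrak p_\theta-\eta p_\theta\|_3\le C\eta^2 .
$$
By (5.12), the inner velocity $v=u_s-\Gamma$ solves
$$
v_t+vv_\theta=-\mathfrak p_\theta .
$$
Near the real axis, its initial value is $b(y)$ and its inlet value is $0$, both up to $O(e^{-\sigma\kappa\tau})$.

Let $\Phi(\xi)=v(0,0)$ for the solution with $v(\cdot,-\tau)=\xi$. The derivative $\partial_\xi v$ solves the conservation law with velocity $v$ and initial value $1$. This is also the equation for the thickness, and the circulation is multiplied by the same factor.

One Duhamel iteration with (5.11) gives
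$$
\Phi=\xi+\eta K_p+O(\eta^2),\qquad\Phi'=1+\eta K_p'+O(\eta^2).
$$
In particular $\Phi(0)=\eta\nu+O(\eta^2)$, continuously in $\nu$. Some $\nu=O(\eta)$ therefore gives $\Phi(0)=0$. Since $\int_{-h}^y\gamma^M=v(y)-v(-h)$, this proves (5.14) and part 1.

On the new layer, vorticity is constant along characteristics, whose speed is $O(\eta)$. At birth, $\epsilon\omega=g^M=-\mathfrak p_\theta$, up to an exponentially small error. Hence
$$
\epsilon\omega=\eta H_p(Y)+O\big(\eta^2(1+Y)e^{-\sigma\kappa Y}\big).
$$
Lemma 2 and the choice of $\delta$ give part 2. The error from (5.13) is harmless because $Y\le n^4$. ∎

## 6. Restoring smoothness

Restrict to $X=\theta=x$, on the cones
$$
\Sigma_r=\{|\operatorname{Im}x|<r+\sigma(1-t)/2\},\qquad r\le1 .
$$
For $t\ge-\tau$ put $W^0=(u,\ \epsilon^{-1}\partial\Pi)+E$. For earlier times put $W^0=W^{(n-1)}$.

Use (5.8), (5.9), (5.13) and Lemma 5 inside the window, and (5.2), (5.3) outside it. On $\Sigma_1$ they give
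$$
|U_x|\le C\eta e^{\sigma\kappa t/2}+L^{-1/3},\qquad|\epsilon g|\le C\eta+L^{-1/3}. \tag{6.1}
$$
For $y\ge L^3$ the first term in the bound for $U_x$ can be omitted.

Since $U$ is real on the real axis, (6.1) implies $|\operatorname{Im}U|\le\sigma/4$. So backward characteristics stay in the cones. Also $\int\|U_x\|_\infty\,dt\le C\eta$.

On $\Sigma_1$, for $t\le-\tau+1$, the components of $Z^\circ$ that appear in the norm are $O(e^{-\sigma\kappa\tau/2})$. This bounds the mismatch at $t=-\tau$. It also bounds the error made by using means in the $E_U$ terms of (5.6), since $E$ vanishes for $t\ge-\tau+1$. Integrating along characteristics, we see that the solution of (2.1) for $W^0$ differs from the configuration of Section 5 by $O(e^{-5c_0\tau})$, on a slightly smaller cone.

The proof of Lemma 3, now with horizontal contours, applies to all perturbations of this thickness and circulation of size at most $\ell^3$. It gives holomorphic, and hence Lipschitz, dependence of the velocity and of $\Pi$. Combined with the characteristic formula for (2.1), this yields
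$$
|\mathcal AW^0+E-W^0|\le e^{-4c_0\tau}\quad\text{on }\Sigma_{7/8},
$$
$$
\sup_{\Sigma_{r-1/(8n)}}|\mathcal AW-\mathcal AW'|\le e^{C_Nn^2}\sup_{\Sigma_r}|W-W'| .
$$
The second estimate holds for $W,W'$ within $e^{-n^3}$ of $W^0$ that agree with $W^0$ before $t=-\tau$.

Take $n$ steps of the iteration $W^{i+1}=\mathcal AW^i+E$. The accumulated factor is $e^{C_Nn^3}$, while $\tau=n^4$. So all iterates are within $e^{-3c_0\tau}$ of $W^0$, and their residuals are within $e^{-3c_0\tau}$ of $E$. By (4.2), they all equal $W^{(n-1)}$ up to time $T_n$.

The last iterate $W^n$ is continuous, by the smoothing property proved in Lemma 7 below. Return to physical units, and mollify $W^n-\chi_nW^{(n-1)}$ in $(a,t)$ at a very small scale. To do this, extend across $a=0$ and average the translates $(a-\alpha,t-\alpha')$ with $0<\alpha'<\alpha$. These translates respect $a\le t$ and preserve vanishing for $t\le T_n$. Add back $\chi_nW^{(n-1)}$ and call the result $W^{(n)}$.

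Then $W^{(n)}$ is smooth and equals $W^{(n-1)}$ for $t\le T_n$. On $\Sigma_{2/3}$,
$$
|W^{(n)}-W^0|+|\operatorname{Res}W^{(n)}-E|\le e^{-2c_0n^4}. \tag{6.2}
$$
In particular, Lemma 6 and (6.1) remain valid for $W^{(n)}$.

Call a family indexed by $n$ *tempered in $C^{s-}$* if, for every $s'<s$, its $C^{s'}$ norm is at most $\exp(C_{s'}n^3)$. The norm is taken in real physical variables, over $0\le t\le T_{n+1}+s_n$. The constant $C_{s'}$ may depend on all fixed parameters. For $s=0$ we use $L^\infty$.

**Lemma 7.** The family $W^{(n)}$ is tempered in $C^{s-}$ for every $s$. So are the associated $\phi$, $J^{\pm1}$, $\omega$ and $\mathbf u$.

*Proof.* Let $W$ range over the iterates above or the $W^{(n)}$. We claim that, for integers $s\ge0$,
$$
W\text{ tempered in }C^{s-}\ \Longrightarrow\ \mathcal AW\text{ tempered in }C^{(s+1)-}. \tag{6.3}
$$

Both $W$ and $\mathcal AW$ are holomorphic, and bounded by $e^{C_Nn^2}$, in $|\operatorname{Im}x|<\ell_n/2$. By interpolation, their $x$-derivatives are tempered in the same class as they are.

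By (6.1), $\int\|U_x\|_\infty\,dt\le Cn$ over the whole history. The characteristic formula then shows that $J^{\pm1}$, $\gamma$ and their $x$-derivatives are tempered in $C^{s-}$. Since
$$
\phi_a=-J,\qquad\phi_x=\int_a^tJ_x,\qquad\phi_t=1-\int_a^t(UJ)_x,
$$
the height $\phi$ is Lipschitz and tempered in $C^{(s+1)-}$. Thus $\omega$ and $\tilde{\mathbf u}$ are tempered in $C^{s-}$ in Eulerian variables.

We now apply Schauder estimates, or $L^p$ estimates when $s=0$, to
$$
\Delta\psi=\omega,\qquad\Delta\psi_t=-\operatorname{div}(\tilde{\mathbf u}\omega).
$$
They give $\mathbf u\in C^{(s+1)-}$ in space and time.

The function $\Pi[\mathbf u]$ is the trace of potentials of order $-1$ of $\omega\mathbf u$. For its time derivative use
$$
\partial_t(\omega\mathbf u)=-\operatorname{div}(\tilde{\mathbf u}\otimes\omega\mathbf u)+\omega(\partial_t+\tilde{\mathbf u}\cdot\nabla)\mathbf u .
$$
After integration by parts, only operators of order at most zero occur. The boundary terms are Poisson and conjugate Poisson integrals of $g\mathbf u$. Hence $\Pi[\mathbf u]\in C^{(s+1)-}$, and by analyticity so is its $x$-derivative. All these bounds are polynomial in the preceding ones, which proves (6.3).

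We now prove by induction on $s$ that $W^{(n)}$, and the iterates $W^i$ with $i\ge s$, are tempered in $C^{s-}$. This holds for $s=0$. By (4.2),
$$
W^{i+1}-\chi_nW^{(n-1)}=\mathcal AW^i-\chi_n\mathcal AW^{(n-1)}-\big(0,\chi_n'u_{\rm in}(\cdot,T_n)\big).
$$
For $i\ge s$, the right side is tempered in $C^{(s+1)-}$. So for $s'<s+1$ and $n>s$,
$$
\|W^{(n)}\|_{C^{s'}}\le e^{C_{s'}n^2}\|W^{(n-1)}\|_{C^{s'}}+e^{C_{s'}n^3}.
$$
The finitely many earlier $W^{(n)}$ are smooth. Iterating this inequality completes the induction. ∎

## 7. Closing the induction

**Hypothesis (H1).** The ratio $\gamma/J$ is constant along complex characteristics. Its birth value in stage $n$ is at most $V_n/s_n$, by (6.1).

In each stage, $\sup|J|^{\pm1}$ grows by a factor of at most $2$. Layers $j\le n-N-2$ lie in $y\ge R/C_N$, and for them the factor is $1+O(\tau L^{-1/3})$. A given layer thus receives at most $N+2$ factors of $2$. The product of its remaining factors is at most $2$ when $n_0$ is large.

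The slope changes by $O(\eta)$ on layers $n-N$ and $n-N-1$, and by $\lesssim L^{-1}$ on the others. Its total is therefore at most $1/10$.

**Hypothesis (H2).** Since $E=0$ for $t\ge T_n+s_n$, the residual bound follows from (6.2). By (2.2),
$$
\partial_tu_{\rm in}=\partial_x\Pi[\tilde{\mathbf u}-\mathbf u]-\operatorname{Res}_g .
$$
In label coordinates,
$$
\tilde{\mathbf u}-\mathbf u=\Big(\operatorname{Res}_U,\ \ \phi_x\operatorname{Res}_U-\partial_x\int_a^tJ\operatorname{Res}_U\Big). \tag{7.1}
$$
Inserting (4.2) and (6.2) gives, on $\Sigma_{1/2}$,
$$
u_{\rm in}(\cdot,t)=\chi_n(t)\,u_{\rm in}(\cdot,T_n)+O\big(e^{-c_0n^4+C_Nn^2}\big). \tag{7.2}
$$
This proves (H2) at the next stage.

**Hypothesis (H3).** The wave $p^1$ that creates a layer also disturbs the other layers. We choose the signs to cancel this effect.

Divide the stages into blocks of $M=\lfloor\eta^{-1/2}\rfloor$. Within a block, choose $\varsigma_n$ so that $\varsigma_nK_{p^1_n}$ has nonpositive inner product in $H^2(-4,4)$ with the sum of its predecessors. This is possible because $p^1_n$ is known at the start of stage $n$. Every partial sum within a block is then $O(\sqrt M)$ in $C^1$.

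Follow a label of layer $j$, at $x=0$, for $j+1\le n\le j+N$. Let $\xi_n$ be its value of $b_n$. Let $J_n$ be its physical thickness per unit of $s_jY$. By Lemma 6,
$$
|\xi_{j+1}|\le2\eta,\qquad J_{j+1}=1+O(\eta),
$$
$$
\xi_{n+1}=2^{-1/N}\Phi_n(\xi_n),\qquad J_{n+1}=\Phi_n'(\xi_n)J_n . \tag{7.3}
$$
The errors omitted from (7.3) accumulate to at most $C_NL^{-1/3}$ over $N$ steps, so we may use the exact recursion. The initial layers fit the same description, with $\Phi_i(\xi)=e^{\delta\eta}\xi$ for $i<n_0$.

Let $\Lambda_i(\xi)$ be either $\Phi_i(\xi)/\xi$ or $\Phi_i'(\xi)$. Let $k_i$ be $K_{p_i^1}(\xi)/\xi$ or $K_{p_i^1}'$, respectively. By (5.14) and Lemma 2,
$$
|\log\Lambda_i(\xi)-\delta\eta-\eta\varsigma_ik_i(\xi)|\le\delta\eta\delta_1|\xi|+C\eta^2. \tag{7.4}
$$

Within a block, $\xi_i$ changes by $O(M\eta)$. So the signed terms in that block sum to
$$
O\big(\eta(\sqrt M+M^2\eta)\big)=O(\eta^{3/4}).
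$$
Since $N=O(\eta^{-1}|\log\eta|)$, the signed terms and the terms $C\eta^2$ together contribute $O(\eta^{1/4}|\log\eta|)$ over any $N$ stages.

Assume (H3) for the preceding stages. Since $1/N=o(\eta)$ as $\eta\to0$, (7.4) first gives
$$
|\xi_i|\le8e^{-\delta\eta(n-i)/2}\qquad(i<n).
$$
Hence $\sum\delta\eta|\xi_i|$ is bounded by an absolute constant. Using (7.4) again gives
$$
\xi_n=\xi_{j+1}\big(e^{\delta\eta}2^{-1/N}\big)^{n-j-1}e^{O(\delta_1)},\qquad J_n=e^{\delta\eta(n-j-1)}e^{O(\delta_1)},
$$
with absolute constants in $O(\delta_1)$. Since $\eta e^{\delta\eta N}=2+O(\eta)$, we obtain $|\xi_n|\le3$.

At $n=j+N$ the layer becomes active. By (4.1) and Lemma 6,
$$
\frac{dy}{dY}=\frac{J_ns_j}{\ell_n}=1+O(\delta_1),\qquad |b_n'(y)-\varsigma_jb_*'(Y)|\le4\delta_1(1+Y)^{-3}.
$$
Its lowest label starts with $\xi=0$, and every $\Phi_i$ fixes $0$. Thus $b_n(0)=o(1)$ as $n_0\to\infty$. Integrating gives
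$$
\|b_n-\varsigma_jb_*\|_{L^\infty(0,\infty)}\le C(b_*)\delta_1\le\delta_0,\qquad |b_n'|\le C_*(1+y)^{-3}.
$$
This proves (H3), including at $n=n_0$, and the induction is complete.

## 8. Proof of the theorem

The $W^{(n)}$ define a smooth $W$ for $t<T$. Call a function *flat* if each of its derivatives is $O(e^{-cn^4})$ on $[T_n,T_{n+1}]$, for some $c>0$. A flat function extends smoothly by zero beyond $T$. The product of a flat function and a tempered one is flat.

By (H2), (6.2), (7.2), Lemma 7 and interpolation, $\operatorname{Res}W$ and $u_{\rm in}$ are flat. By (7.1), so is
$$
\mathcal E=\omega_t+\mathbf u\cdot\nabla\omega=(\mathbf u-\tilde{\mathbf u})\cdot\nabla\omega .
$$
Put $\mathbf f=(\partial_y,-\partial_x)G\mathcal E$, which is flat.

The field $\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u-\mathbf f$ is curl free. Its circulation along $y=1$ vanishes, because there $\omega=0$, $w=1$ and $\int u\,dx=0$. It is therefore the gradient of a periodic function. So $\mathbf u$ solves the Euler equations with force $\mathbf f$.

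We make four adjustments. Each leaves the force smooth for $t<T$ and flat.

1. Subtract $(\partial_y,-\partial_x)(y\chi(y)u_{\rm in})$ from $\mathbf u$. This enforces the boundary conditions of (1.1).
2. Multiply $\mathbf u-(0,1)$ by a time cutoff that vanishes near $0$ and equals $1$ near $T$.
3. Add $(\alpha_1(t)y,0)$, with $\alpha_1\in C_c^\infty(0,T)$ chosen so that $\int_0^T\!\int_\Omega f_1=0$. Then add $(\alpha_2(t)\chi_1(y),0)$, where $\chi_1\in C_c^\infty(0,1)$, $\int_\Omega\chi_1=1$ and $\alpha_2(t)=\int_t^T\!\int_\Omega f_1$. Now $\int_\Omega f_1=0$ at every time.
4. Replace $\mathbf f$ by its Leray projection, absorbing the difference into the pressure.

The resulting force has all the stated properties. Testing the equation with $\mathbf u-(0,1)$ bounds the energy.

Throughout stage $n$, the active layer has horizontal velocity $V_n(b_n+O(\eta))$ at $x=0$. Since $b_n\in\mathcal B$,
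$$
\|\mathbf u(t)\|_\infty\ge\tfrac12\,2^{n/N}\qquad(T_n\le t\le T_{n+1},\ n\text{ large}).
$$
On this interval $|\log(T-t)|$ is comparable to $n^2$, which gives the velocity bound.

The active layer also carries vorticity at least $c/s_n$, for a time $n^4s_n$. Hence $\int_0^T\|\omega\|_\infty\,dt=\infty$. ∎
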